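# Divergence of the Formal Integrals of Motion near Separable Cubic Potentials

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask when the formal integrals of the Hamiltonian $H=\frac12(X^2+Y^2+\omega_1^2x^2+\omega_2^2y^2)+\epsilon(\eta xy^2+\alpha x^3+\beta x^2y+\gamma y^3)$ converge. We fix $\alpha\gamma\neq0$ and $\omega_1/\omega_2\ne2,\frac12$. For every sufficiently small coupling $(\eta,\beta)$, we prove that a convergent integral independent of $H$ exists only if the potential is separable. There is no other condition on the frequencies and no exceptional set of couplings. The same holds for the ratios $2$ and $\frac12$ when the resonant cubic term is absent. Divergence therefore occurs on an open set of cubic potentials, and also on an open set of analytic potentials. The proof follows resonant periodic orbits from the minimum of the potential up to its maximum, where they cannot survive. We also show that the non-resonant integral develops a secular term of order $\epsilon^6$ in the case $\omega_1/\omega_2=3/1$, $\beta=\gamma=0$, where none was expected.

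## 1. Introduction

Near a stable equilibrium most orbits of a Hamiltonian system of two degrees of freedom are ordered, and a few terms of a formal ("third") integral describe them well [1]. If the whole series converges, the system is integrable near the equilibrium, however chaotic it may be at larger energies. Otherwise the series is only asymptotic and has to be truncated at an optimal order [2].

We study this alternative for

$$H=H_0+\epsilon H_1=\tfrac12(X^2+Y^2+\omega_1^2x^2+\omega_2^2y^2)+\epsilon(\eta xy^2+\alpha x^3+\beta x^2y+\gamma y^3).\tag{1}$$

A formal integral is a series $\Phi=\sum\epsilon^n\Phi_n$ with $[\Phi,H]=0$, whose terms are homogeneous polynomials of successive degrees. By rescaling the variables we set $\epsilon=1$, so that $\Phi$ is a power series in $x,y,X,Y$. We call $\Phi$ *nontrivial* if it is not a power series in $H$.

Contopoulos, Tzemos and Zanias [3], continuing [4], constructed the first terms of such integrals for irrational $\omega_1/\omega_2$ and for several resonances. Their method gave no integral when $\omega_1=\omega_2$ and $\eta\alpha\beta\gamma\ne0$. The normal form of Birkhoff and Gustavson [5] does supply one (Section 5). The real limitation of these series is thus their convergence.

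Siegel [6] proved that divergence is generic among analytic Hamiltonians. Pérez-Marco [7] showed that in an affine family with fixed non-resonant quadratic part, a given formal integral converges either always or almost never. Krikorian [8] and Fayad [9] proved that the normal form itself generically diverges, and [9] gives specially constructed entire examples for all non-resonant frequencies. These results do not decide the question for a given member of (1), and they allow the convergent cases to be dense. The usual non-integrability tests, based on split separatrices [10] or on monodromy [11], exclude integrals in large domains. They do not exclude an integral confined to an arbitrarily small neighbourhood of the origin.

Our main result decides the question for every potential close to the separable ones.

**Theorem 1.** *Let $\omega_1,\omega_2>0$ and $\alpha\gamma\ne0$. There is $\delta_1>0$ with the following property. For $|\eta|+|\beta|<\delta_1$, the Hamiltonian (1) has a nontrivial integral analytic in some neighbourhood of the origin if and only if*

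*(a) $\eta=\beta=0$, in the case $\omega_1/\omega_2\ne1,2,\frac12$;*

*(b) $3(\alpha\eta+\beta\gamma)=\eta^2+\beta^2$, in the case $\omega_1=\omega_2$;*

*(c) $\beta=0$, in the case $\omega_1=2\omega_2$, $\eta=0$ (and $\eta=0$, in the case $\omega_2=2\omega_1$, $\beta=0$).*

*These conditions say that the potential separates in Cartesian coordinates, rotated in case (b). When they fail, every nontrivial formal integral has zero radius of convergence. In case (a), $\delta_1$ is locally uniform in $\omega_1,\omega_2,\alpha,\gamma$.*

For example, for any $\omega_1/\omega_2\neq2$ the third integral of $H_1=x^3+y^3+xy^2/N$ diverges for all large $N$. For the ratio $2$ the same is true of $x^3+y^3+x^2y/N$. As far as we know, no open set of divergent cases was previously known at a stable equilibrium in two degrees of freedom.

The proof starts from Poincaré's observation that an integral forces the existence of tori filled with periodic orbits. Moser [12] excluded such families for a polynomial map by a global algebraic argument, which is not available for flows. Arnaud, Massetti and Sorrentino [13] and Fierobe and Sorrentino [14] showed that in analytic families of twist maps such tori exist either for all parameter values or for a discrete set. We use the energy as a parameter in the same spirit. Our system has no global twist map and its orbits can escape, so we continue the tori by a parity count instead. The contradiction comes from Melnikov's integral [10].

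In Section 2 we state a more general theorem and study the orbits near the maximum of the potential. In Section 3 we describe the invariant curves, uniformly down to zero energy. In Section 4 we count the periodic orbits and prove the general theorem. In Section 5 we deduce Theorem 1 and treat the special resonances. Section 6 contains our conclusions, and the Appendix gives the calculation for the resonance $3/1$.

## 2. Weak coupling of two cubic oscillators

We put $x=a_1u$, $y=a_2v$, with $a_1=-\omega_1^2/(3\alpha)$ and $a_2=-\omega_2^2/(3\gamma)$. Then

$$H=m_1e_1+m_2e_2+W(u,v),\qquad m_i=\omega_i^2a_i^2/6,\tag{2}$$

where $W$ is the coupling and

$$e_1=3\dot u^2/\omega_1^2+3u^2-2u^3,\qquad e_2=3\dot v^2/\omega_2^2+3v^2-2v^3 .$$

The equations of motion give

$$\ddot u=-\omega_1^2(u-u^2)-W_u/a_1^2,\qquad m_1\dot e_1=-W_u\dot u,\tag{3}$$

and similarly for $v$.

For $W=0$ the oscillations with $0<e_i<1$ have the classical period $\tau(e_i)/\omega_i$, where $\tau(e)=2\pi\,{}_2F_1(\frac16,\frac56;1;e)$. In particular $\tau'>0$ on $[0,1)$. The separatrices $e_i=1$ are

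$$u_0(t)=1-\tfrac32\operatorname{sech}^2(\omega_1t/2),\qquad v_0(t)=1-\tfrac32\operatorname{sech}^2(\omega_2t/2).$$

We allow any real function $W$ that vanishes to third order at the origin and is holomorphic and bounded in the complex domain $|u|,|v|<3$. We set $\delta=\sup|W|$ on this domain and assume:

**(N)** $W$ has no term $uv^2$ if $\omega_1=2\omega_2$, and no term $u^2v$ if $\omega_2=2\omega_1$.

The Melnikov function is

$$M(s)=\int_{-\infty}^{\infty}W_u\big(u_0(t),v_0(t-s)\big)\,\dot u_0(t)\,dt .\tag{4}$$

Let $E_1=\frac14\min(m_1,m_2)$. For $0<E<E_1$, let $S_E$ be the component of $H=E$ that surrounds the origin.

**Theorem 2.** *For every $\mu>0$ there is $\delta_0>0$ with the following property. Assume (N), $0<\delta<\delta_0$ and $\sup_s|M(s)|\ge\mu\delta$. Then for all but countably many $E\in(0,E_1)$, every real-analytic function on $S_E$ that is invariant under the flow is constant. Every integral analytic near the origin is a power series in $H$.*

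The hypotheses with strict inequalities define an open set of couplings satisfying (N).

Below, $C$ and $c$ are positive constants that depend only on $\omega_i,m_i,\mu$ and may change from line to line. We decrease $\delta_0$ finitely many times. All constants are locally uniform in $m_1,m_2$, and also in $\omega_1,\omega_2$ away from the ratios $2,\frac12$. We call the region $|u|,|v|\le2$ the *box*.

### 2.1 Bounds for the periodic orbits

**Lemma 1.** *A periodic orbit contained in the box satisfies*

$$-\tfrac12-C\delta\le u\le1+C\delta,\qquad e_1\le1+C\delta\,(|1-u|+\delta),$$

*and the same inequalities for $v,e_2$.*

*Proof.* At a local maximum $t_*$ of $u$ we have $\ddot u\le0$. By (3), $-C\delta\le u(t_*)\le1+C\delta$. This proves the upper bound on $u$, and it gives
$$e_1(t_*)=1-(1-u)^2(1+2u)\le1.$$
Any time $t$ is joined to such a $t_*$ by an interval on which $u$ is monotone. Integrating (3) over this interval we find $e_1(t)\le1+C\delta\,(u(t_*)-u(t))$, which gives the bound on $e_1$. The lower bound on $u$ follows from $3u^2-2u^3\le e_1$. ∎

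In the region of Lemma 1 we have $e_1\ge u^2/2$, $e_2\ge v^2/2$ and $|W|\le C\delta(u^2+v^2)$. Therefore

$$m_1e_1+m_2e_2=H\,(1+O(\delta)).\tag{5}$$

### 2.2 Orbits near the maximum of the potential

On the square $\frac34\le u,v\le\frac54$ the potential is strictly concave. It has there a single critical point, at $(1,1)+O(\delta)$, with energy
$$E_*=m_1+m_2+W(1,1)+O(\delta^2).$$
We put $E_2=E_*-\delta^2$.

Since $\int W_u(u_0,1)\dot u_0\,dt=0$, we have $|M(s)|\le C\delta\int|v_0(t-s)-1|\,|\dot u_0(t)|\,dt$. The last integral tends to zero as $|s|\to\infty$. Hence we can fix $s$ with $|s|\le C$ and $|M(s)|\ge\mu\delta$.

We use the plane of initial conditions

$$\Sigma:\quad(u,\dot u,v,\dot v)=\big(-r_1/2,\ 0,\ r_2v_0(-s),\ r_2\dot v_0(-s)\big),\qquad0<r_1,r_2<1+c.$$

Here $c$ is so small that $v$ stays a fixed distance below $1$. On $\Sigma$ the quantity $e_i$ depends only on $r_i$, equals $1$ at $r_i=1$, and satisfies $cr_i\le de_i/dr_i\le Cr_i$.

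**Lemma 2.** *No periodic orbit of energy $E_2$ contained in the box meets $\Sigma$.*

*Proof.* Suppose that such an orbit starts on $\Sigma$ at $t=0$. Its energy equation is

$$m_1(e_1-1)+m_2(e_2-1)=W(1,1)-W(u,v)+O(\delta^2).\tag{6}$$

By Lemma 1 both terms on the left are at most $C\delta$, so both are $O(\delta)$. Thus $r_i=1+O(\delta)$. On any fixed interval $|t|\le L$ the orbit is then within $C_L\delta$ of $(u_0(t),v_0(t-s))$, together with its velocity.

Given a small $\sigma>0$, choose $L$ so that $u_0(\pm L)$ and $v_0(\pm L-s)$ are within $\sigma/2$ of $1$. For small $\delta\le\sigma$ we then have $|u-1|,|v-1|\le\sigma$ at $t=\pm L$. At these two times Lemma 1 bounds both terms on the left of (6) from above by $C\sigma\delta$, while the right side is $O(\sigma\delta)$. Hence $e_1(\pm L)=1+O(\sigma\delta)$.

The tails $|t|>L$ contribute $O(\sigma\delta)$ to (4), so (3) gives
$$m_1\,[e_1(L)-e_1(-L)]=-M(s)+O(\sigma\delta)+O(C_L\delta^2).$$
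Therefore $\mu\le C\sigma+C_L\delta$. This is false if we take first $\sigma$ and then $\delta$ small. ∎

## 3. Invariant curves for an arbitrary ratio of frequencies

### 3.1 The return map

Let $(I_i,\theta_i)$ be the action-angle variables of the uncoupled oscillators inside their wells, with $\theta_i=0$ at the left turning point. We fix a small $\kappa>0$ and consider the part of the wells where
$$\tfrac14\le e_1/e_2\le4,\qquad 0<e_i\le1-\kappa .$$
We also put $\nu=\omega_2/\omega_1$.

Near the level $H=E$ we set $I_i=EJ_i$ and divide $H$ by $E$. Then $J$ ranges over a compact subset of the positive quadrant that does not depend on $E$. The functions $u/\sqrt E$ and $v/\sqrt E$ are analytic in $J,\theta,\sqrt E$, up to and including $E=0$. Consequently

$$H/E=h_E(J)+\sqrt E\,W_3(J,\theta)+O(E\delta),\qquad h_E=\omega_1J_1+\omega_2J_2+O(E).$$

Here $W_3=O(\delta)$ is the cubic part of $W$ evaluated on the harmonic motion. These and the following estimates hold on complex neighbourhoods of fixed width.

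The function $W_3$ has only harmonics $k_1\theta_1+k_2\theta_2$ with $|k_1|+|k_2|=1$ or $3$. By (N), none of those present has $k_1\omega_1+k_2\omega_2=0$. A canonical transformation with generator of size $\sqrt E\,\delta$ therefore removes $W_3$ and leaves

$$H/E=h_E(J)+O(E\delta).$$

We keep the names $J,\theta$ for the new variables, which differ from the old ones by $O(\delta)$. On the level $H=E$ we use $\theta_1$ as the time and obtain

$$\frac{d\theta_2}{d\theta_1}=\nu+E\,b_E(J_2)+O(E\delta),\qquad\frac{dJ_2}{d\theta_1}=O(E\delta).\tag{7}$$

The function $b_E$ is defined by $\nu+Eb_E=\nu\,\tau(e_1)/\tau(e_2)$ along $h_E=1$. Along this curve $e_2$ increases and $e_1$ decreases with $J_2$, at rates comparable to $E$. Hence $-C\le b_E'\le-c$, and $b_E=0$ where $e_1=e_2$.

The return map $P$ of the section $\theta_1=0$ is

$$\theta_2'=\theta_2+2\pi\nu+2\pi E\,b_E(J_2)+O(E\delta),\qquad J_2'=J_2+O(E\delta).\tag{8}$$

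It is exact and area preserving, so every closed curve around the annulus meets its image. It also has the twist property $\partial\theta_2'/\partial J_2<0$.

We use the following form of Moser's small twist theorem ([15]; [16], §32).

> Consider real-analytic maps $\theta'=\theta+\theta_0+\chi(r+f)$, $r'=r+\chi g$ of an annulus of given width, with $0<\chi\le1$, under which every closed curve around the annulus meets its image. If $f$ and $g$ are sufficiently small on a complex neighbourhood of given width, there is an analytic invariant curve, as $C^1$-close to a circle $r=\text{const}$ as we wish, on which the map is conjugate to an irrational rotation. The required smallness does not depend on $\theta_0$ or $\chi$.

We apply it to (8) with $\chi=cE$ and with $r$ a constant multiple of $b_E(J_2)$. Given $\sigma>0$, for small $\delta$ and uniformly in $E$, every annulus of width $\sigma$ in $J_2$ contains an invariant graph of slope less than $\sigma$ on which all orbits are dense.

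By (7), any invariant graph of slope less than $\sigma$ generates an invariant torus

$$J_2=G(\theta_1,\theta_2),\qquad|dG|\le C\sigma .\tag{9}$$

An orbit cannot cross these tori, so we obtain the following confinement.

**(K)** An orbit that passes through a point of the wells with $\frac13\le e_1/e_2\le3$ and $0<e_i\le1-2\kappa$ keeps $e_1/e_2$ within one per cent of its initial value for all time.

### 3.2 Admissible orbits

We call a periodic orbit of positive energy *admissible* if it lies in the box and in the cone $e_2/2\le e_1\le2e_2$. By (5), $e_1$ and $e_2$ are positive along it, so the zeros of $u$ and $v$ are simple.

The orbit has *type* $(p,q)$ if $u$ has $2p$ zeros and $v$ has $2q$ zeros in its least period. If its energy is at most $E_1$, then $e_i\le\frac12$ and (7) applies. In that case $\theta_1$ and $\theta_2$ advance by $2\pi p$ and $2\pi q$.

**Lemma 3.** *There is $c_0>0$ such that an admissible orbit of energy $E$ that touches the boundary of the cone satisfies $|q/p-\nu|\ge c_0E$.*

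*Proof.* By symmetry we may assume that $e_1=2e_2$ at some time. Lemma 1 and (5) give $E\le m_1+m_2/2+C\delta$. Thus
$$A=\frac{E}{m_1+2m_2/3}\le1-3\kappa,$$
provided $\kappa$ was chosen small in terms of $m_1,m_2$.

If $e_1/e_2$ took the value $3/2$, we would have there $e_1=A(1+O(\delta))\le1-2\kappa$, and (K) would be contradicted. So $e_1>\frac32e_2$ on the whole orbit. By (5),

$$e_1\ge0.95A,\qquad e_2\le0.7A .$$

If $E\le E_1$, these inequalities and (7) give $d\theta_2/d\theta_1\ge\nu+cE$, and the lemma follows.

If $E\ge E_1$, then $A\ge c$ and $e_2\ge c$. We compare with the uncoupled motions:

- A $u$-motion with $0.95A\le e_1\le1$ needs more than the time $\tau(0.9A)/\omega_1$ to pass from one upward zero to the next.
- A $v$-motion with $c\le e_2\le0.7A$ needs less than $\tau(0.8A)/\omega_2$.

These statements concern bounded times and compact sets of initial data. They persist for small $\delta$, also when $e_1$ exceeds $1$ by $O(\delta)$. The period $T$ therefore satisfies
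$$p\,\tau(0.9A)/\omega_1\le T\le q\,\tau(0.8A)/\omega_2 .$$
Hence $q/p\ge\nu+c$, which is enough because $E$ is bounded. ∎

## 4. Counting the resonant periodic orbits

### 4.1 The number of orbits is even

Fix $E_0\in(0,E_1)$ and coprime positive integers $p,q$ with $|q/p-\nu|<c_0E_0$. Let $Z$ be the set of points of $\Sigma$ with $E_0\le H\le E_2$ that lie on admissible orbits of type $(p,q)$. Let $N(E)$ be the number of points of $Z$ with $H=E$.

**Lemma 4.** *$N(E)$ is finite and even for all but finitely many $E\in[E_0,E_2]$.*

*Proof.* We proceed in four steps.

**1. The periods are bounded.** For energies up to $E_1$ this follows from $\dot\theta_1\ge c$.

For larger energies we have $c\le e_i\le1+C\delta$. An uncoupled motion with $c\le e_1\le1$ and $u(t)\le\frac34$ changes sign within a bounded time before or after $t$. By compactness this remains true for our orbits, and likewise for $v$.

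Suppose that the periods were unbounded. Since $u$ and $v$ have only $2p+2q$ zeros per period, there would be arbitrarily long intervals without zeros. Passing to a limit, we would obtain an orbit of energy at most $E_2$ that stays forever in the square $\frac34\le u,v\le\frac54$.

The potential is concave in this square. So the squared distance from its critical point, measured in $x,y$, is a convex function of time. Being bounded, this function is constant, and the orbit is the critical point itself. That is impossible, because $E_*>E_2$.

**2. $Z$ is compact and locally analytic.** A limit of our orbits is an admissible periodic orbit. Its zeros are simple, so their numbers are preserved. As $p,q$ are coprime, the limiting period is its least period. Also $cE_0\le e_i\le1+C\delta$, so $Z$ stays away from the edges of $\Sigma$. Thus $Z$ is compact and the period is continuous on it.

By Lemmas 1 and 3, all these orbits lie in the *interior* of the box and of the cone. Let $z_0\in Z$, and let $\varphi_t$ be the flow. For $z$ near $z_0$, let $T(z)$ be the time, close to the period of $z_0$, at which $\varphi_t(z)-z$ is orthogonal to the vector field at $z_0$. This time is analytic in $z$. Near $z_0$, the set $Z$ is therefore defined in $\Sigma\cap\{E_0\le H\le E_2\}$ by the analytic equations $\varphi_{T(z)}(z)=z$.

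**3. $Z$ has no interior points.** Near $Z$ the coordinates $r_1,r_2$ are comparable, so $\partial H/\partial r_2>0$. The level curves of $H$ in $\Sigma$ are thus graphs over $r_1$ there.

Suppose that $Z$ has an interior point on a level $E\in(E_0,E_2)$. By the identity theorem, the interior points of $Z$ on this level form a closed set, hence a compact one. This set has a point with largest $r_1$. But the level curve through that point continues inside the interior of $Z$ with larger $r_1$, a contradiction.

**4. The count.** We have shown that $Z$ is a compact semi-analytic set of dimension at most one, hence a finite graph. We subdivide it so that $H$ is constant or strictly monotone on each edge.

An even number of edges meet at every vertex with $E_0<H<E_2$. Indeed, each real branch of a plane analytic curve has a Puiseux parametrization by an open interval and contributes two half-branches (see also [17]). By Lemma 2, $Z$ does not reach the level $E_2$.

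Let $E>E_0$ be different from the values of $H$ at the vertices. Then $Z\cap\{H\ge E\}$ is a finite graph whose vertices of odd degree are exactly the $N(E)$ points on the level $E$. A finite graph has an even number of such vertices. ∎

### 4.2 An integral makes the number odd

**Lemma 5.** *Let $0<E<E_1$, and suppose that $S_E$ carries a non-constant analytic function $F$ invariant under the flow. Then there are coprime $p,q$ with $|q/p-\nu|<c_0E/2$ such that exactly one point of $\Sigma\cap\{H=E\}$ lies on an admissible orbit of type $(p,q)$.*

*Proof.* On the section we write $\theta,J$ for $\theta_2,J_2$. The restriction of $F$ to the section is invariant under $P$. It is not locally constant, because $S_E$ is connected.

The annulus where $0.9<e_1/e_2<1.1$ and $|b_E|<c_0/4$ has width at least $c$. It therefore contains an invariant graph $\Gamma:J=g(\theta)$ with dense orbits and slope less than $\sigma$. The function $F$ has a constant value $F_0$ on $\Gamma$. Write
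$$F-F_0=(J-g(\theta))^kf(\theta,J),$$
with $f$ not identically zero on $\Gamma$.

The zeros of $f$ on $\Gamma$ are the points where $F-F_0$ vanishes to order greater than $k$. They form a closed invariant proper subset of $\Gamma$, so there are none. Hence $\tilde F=(J-g)|f|^{1/k}$ is an invariant analytic function with $\tilde F_J\ne0$ near $\Gamma$.

The nearby level curves $\Gamma_t=\{\tilde F=t\}$ are invariant graphs of slope less than $\sigma$. On each of them $P$ preserves the measure $d\theta/|\tilde F_J|$, so it is conjugate to a rotation.

By the twist property, the circle maps on the curves $\Gamma_t$ are strictly ordered in $t$. Their rotation number is continuous in $t$ and irrational at $t=0$, so it is not constant near $t=0$ ([18], §11.1). It therefore takes a rational value $q/p$ for some small $t$, and $|q/p-\nu|<c_0E/2$ by (8). This curve $\Gamma_t$ generates a torus (9) filled with admissible orbits of type $(p,q)$.

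There are no other such orbits of energy $E$. Let $\psi$ be the lifted circle map on $\Gamma_t$, so that $\psi^p(\theta)=\theta+2\pi q$. An admissible orbit off the torus remains on one side of it, say above. By the twist property its successive angles on the section satisfy $\theta^{(n+1)}<\psi(\theta^{(n)})$. Hence $\theta^{(p)}<\theta^{(0)}+2\pi q$, and its type is not $(p,q)$. Below the torus the inequalities are reversed.

It remains to intersect the torus with $\Sigma$. In the original action-angle variables, $\Sigma$ is given by $\theta_1=0$, with $\theta_2$ an analytic function of $\sqrt{I_2}$. So the part of $\Sigma\cap\{H=E\}$ where $\frac13\le e_1/e_2\le3$ is a curve parametrized by the new variable $J_2$, with $|d\theta_i/dJ_2|\le C$. If $\sigma$ was chosen small enough, (9) shows that $J_2-G(\theta_1,\theta_2)$ increases strictly along this curve and changes sign. There is exactly one intersection. ∎

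### 4.3 Proof of Theorem 2

Suppose that $S_E$ carries a non-constant analytic invariant function. Take $p,q$ from Lemma 5 and a rational number $E_0\in(E/2,E)$. Then Lemma 4 applies and $N(E)=1$. So $E$ is one of the finitely many exceptional values belonging to the triple $(p,q,E_0)$. There are countably many triples, which proves the first assertion.

Now let $F$ be an integral analytic near the origin. It is constant on $S_E$ for a dense set of small $E$, so $dF\wedge dH=0$. Its lowest non-constant homogeneous term, of degree $d$, is then constant on the ellipsoids $H_0=\text{const}$. Thus $d$ is even and this term is a multiple of $H_0^{d/2}$. We subtract the same multiple of $H^{d/2}$ and repeat. This shows that $F$ is a power series in $H$. ∎

## 5. Cubic perturbations and special cases

We first recall why a nontrivial formal integral exists. The normal form $K$ of Birkhoff and Gustavson [5] commutes with $H_0$, so $K-H_0$, expressed in the original variables, is a formal integral. Under (N) it starts at degree four, with
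$$K_4=-\frac{15}4\left(\frac{\alpha^2I_1^2}{\omega_1^4}+\frac{\gamma^2I_2^2}{\omega_2^4}\right)+O(\delta).$$
For small $\delta$ this is not a multiple of $H_0^2$, so the integral is nontrivial. This includes the case $\omega_1=\omega_2$, $\eta\alpha\beta\gamma\ne0$. Whenever this integral diverges, so does the normalizing transformation.

A separable potential has the convergent integral $\frac12(X^2+\omega_1^2x^2)+\alpha x^3$, in the coordinates in which it separates. We must prove the converse part of Theorem 1.

### 5.1 General ratio of frequencies

For the Hamiltonian (1) we have $W=Auv^2+Bu^2v$, with $A=\eta a_1a_2^2$ and $B=\beta a_1^2a_2$. Put $f=u_0-1$ and $g=v_0-1$. Their equations of motion give
$$u_0^2-1=f+\ddot f/\omega_1^2,\qquad v_0^2-1=g+\ddot g/\omega_2^2 .$$
Since $g$ is even, (4) becomes a sum of two convolutions,
$$M=A\,\dot f*(g+\ddot g/\omega_2^2)+B\,(\dot f+\dddot f/\omega_1^2)*g .$$
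Its Fourier transform is

$$\hat M(k)=ik\,\hat f(k)\,\hat g(k)\left[A+B-k^2\left(\frac A{\omega_2^2}+\frac B{\omega_1^2}\right)\right].\tag{10}$$

Here $\hat f(k)=-6\pi k/(\omega_1^2\sinh(\pi k/\omega_1))$, and $\hat g$ is the same with $\omega_2$. Neither vanishes.

If $\omega_1\ne\omega_2$, the bracket in (10) vanishes identically only for $A=B=0$. The linear map $(A,B)\mapsto M$ is then injective, so $\sup|M|\ge\mu\delta$, with $\mu>0$ locally uniform in the frequencies. For $\omega_1/\omega_2\neq2,\frac12$ condition (N) is void, and Theorem 2 gives part (a).

### 5.2 Resonance $\omega_1/\omega_2=2/1$

Condition (N) now means $\eta=0$. Equation (10) and Theorem 2 give part (c), and the ratio $1/2$ is symmetric. If $\eta\ne0$, the resonant cubic term dominates the twist at low energies, and (8) is not valid.

### 5.3 Special resonance $\omega_1/\omega_2=1/1$

Here $H_0$ is invariant under rotations of the plane $(x,y)$. At $\eta=\beta=0$, a rotation changes $\beta$ at the rate $\pm3\alpha\ne0$. By the implicit function theorem, a small rotation brings any nearby cubic to the form
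$$\alpha'x^3+\gamma'y^3+\eta'xy^2,$$
with $\alpha',\gamma'$ close to $\alpha,\gamma$ and $\eta'$ small. If $\eta'=0$ the potential is separable. If $\eta'\ne0$, then $A\ne0=B$ in (10). Theorem 2 then applies, since $\delta_0$ is locally uniform in $m_1,m_2$.

To express this in the original coefficients, let $\Delta=3(\alpha\eta+\beta\gamma)-\eta^2-\beta^2$. Then
$$8\Delta=\big[(3\alpha+\eta)^2+(3\gamma+\beta)^2\big]-9\big[(\alpha-\eta)^2+(\gamma-\beta)^2\big].$$
The two brackets are $16$ times the squared amplitudes of the first and third harmonics of $H_1(\cos\phi,\sin\phi)$. So $\Delta$ is invariant under rotations and equals $\eta'(3\alpha'-\eta')$. For small $\eta'$ it vanishes only when $\eta'=0$. This proves part (b) and completes the proof of Theorem 1. ∎

### 5.4 Resonance $\omega_1/\omega_2=3/1$

For $\alpha\gamma\ne0$ this resonance is covered by part (a). For $\beta=\gamma=0$ it was found in [3] that the non-resonant integral has no secular terms up to order $\epsilon^4$, and it was suggested that none appear later. This suggestion fails.

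**Proposition.** *Let $\omega_1=3$, $\omega_2=1$ and $\beta=\gamma=0$. If the integral $\Phi=\frac12(X^2+9x^2)+\epsilon\Phi_1+\dots$ can be continued up to $\Phi_6$ without secular terms, then*
$$\eta\,(\alpha-2\eta)\,(9\alpha^2+1096\alpha\eta-3033\eta^2)=0 .$$

In particular, this series does not exist for $H_1=xy^2$. The proof is given in the Appendix.

## 6. Conclusions

Near the separable potentials $\alpha x^3+\gamma y^3$, $\alpha\gamma\ne0$, we have determined exactly when the third integral converges. In the cases of Theorem 1, every small coupling that destroys separability makes all nontrivial formal integrals diverge. This holds for rational, Diophantine and Liouville frequency ratios alike. Moreover, only countably many small energy surfaces can carry a non-constant analytic integral.

The obstruction does not have to be detected near the origin, where the resonant terms are of very high order. A resonant torus found there can be followed up to the maximum of the potential, where a first-order Melnikov calculation excludes it.

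The result has three limitations. We have not computed the threshold $\delta_1$. The resonance $2/1$ with $\eta\neq0$, and its mirror case, are not covered. Finally, the theorem does not reach strongly coupled potentials, such as that of Hénon and Heiles.

## Appendix: The secular term in the resonance 3/1

We may assume $\eta\ne0$ and rescale so that $\eta=1$. We put $a=3\alpha$.

We normalize $H$ up to degree eight, preserving the symmetry $(y,Y)\to(-y,-Y)$. In the usual complex coordinates $z_1,z_2$, the first resonant monomials that are even in $z_2,\bar z_2$ and are not functions of the actions have degree eight. Thus, up to this degree,
$$K=H_0+K'(I_1,I_2)+Rz_1^2\bar z_2^6+\bar R\bar z_1^2z_2^6,$$
where $K'$ is at least quadratic in the actions.

A bracket with a function of the actions preserves each harmonic. The harmonic $2\theta_1-6\theta_2$ first occurs in degree eight, and it commutes with $H_0$. So the only contribution to $z_1^2\bar z_2^6$ in $[\Phi,K]$ comes from the quadratic part of $\Phi$, and it is a nonzero multiple of $R$. The hypothesis of the Proposition therefore implies $R=0$.

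In that case the complex plane $\bar z_1=z_2=0$ is invariant and carries the linear flow, up to degree seven. Consequently the equations
$$\ddot x+9x=-ax^2-y^2,\qquad\ddot y+y=-2xy$$
are solved up to degree seven by sums
$$x=\sum x_{jk}\,\xi^j\zeta^k,\qquad y=\sum y_{jk}\,\xi^j\zeta^k,\qquad\xi\propto e^{3it},\quad\zeta\propto e^{-it}.$$
Here $x_{10}=y_{01}=1$, and $k$ is even in $x$ and odd in $y$. The coefficients satisfy
$$\big((3j-k)^2-9\big)x_{jk}=(ax^2+y^2)_{jk},\qquad\big((3j-k)^2-1\big)y_{jk}=2(xy)_{jk}.$$
These equations determine the following values successively.

| Coefficient | $j=0$ | $j=1$ |
|---|---|---|
| $y_{j1}$ | $1$ | $2/3$ |
| $x_{j2}$ | $-1/5$ | $(3a-10)/60$ |
| $y_{j3}$ | $-1/20$ | $(7-a)/10$ |
| $x_{j4}$ | $(2a-5)/350$ | $(9a^2+170a-1400)/8400$ |
| $y_{j5}$ | $(4a-3)/8400$ | $(9a^2+353a-2589)/12600$ |
| $x_{j6}$ | $(75+280a-96a^2)/1134000$ | resonant |

For $(j,k)=(1,6)$ the left side of the $x$-equation is zero. Half of its right side is
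$$a(x_{06}+x_{02}x_{14}+x_{04}x_{12})+y_{15}+y_{03}y_{13}+y_{05}y_{11}=-\frac{(a-6)(3a^2+1096a-9099)}{226800}.$$
This must vanish, and $a=3\alpha/\eta$ gives the Proposition. The factor $a-6$ corresponds to the known integrable case $\alpha=2\eta$. ∎
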